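\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[utf8]{inputenc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cL}{\mathcal L}
\newcommand{\la}{\langle\lambda\rangle}
\DeclareMathOperator{\re}{Re}
\numberwithin{equation}{section}

\begin{document}
\title{Uniform controllability of the Korteweg--de Vries equation in the zero-dispersion limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the control of the Korteweg--de Vries equation $u_t+(M+u)u_x+\nu u_{xxx}=0$ on $(0,L)$ as $\nu\to0$. The control is either the left Dirichlet datum or a force supported in a subinterval $(l_1,l_2)$. For the linearized equation with $M<0$, we prove that the minimal time for uniform null controllability is $3L/|M|$ in the first case and $\max\{l_1,3(L-l_2)\}/|M|$ in the second. For the boundary control we also find the exact exponential rate of the cost for $T>L/|M|$, and we show that no time suffices when $M>0$. Finally, for $M<0$ the nonlinear equation is shown to be uniformly null controllable, with exponentially small controls of either kind, from every datum in $L^2(dx/(L-x))$ whose supremum is less than $3|M|/2$. No smallness or lower bound is assumed.
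\end{abstract}
\maketitle

\section{Introduction}

Long waves of small amplitude on a uniform current are modelled by the Korteweg--de Vries (KdV) equation
\[
u_t+Mu_x+uu_x+\nu u_{xxx}=0,
\]
where $M\ne0$ is the transport speed and $\nu>0$ measures the dispersion. In a channel that is long compared with the dispersive length, $\nu$ is a small parameter. The limit $\nu\to0$ is singular. When the inviscid solution breaks, the KdV solution develops oscillations of amplitude $O(1)$ and wavelength $O(\sqrt\nu)$, and it does not converge to the entropy solution \cite{LL}.

We consider the control system
\begin{equation}\label{NL}
\left\{
\begin{array}{ll}
u_t+Mu_x+uu_x+\nu u_{xxx}=f&\text{in }(0,T)\times(0,L),\\
u(t,0)=v(t),\quad u(t,L)=u_x(t,L)=0&\text{in }(0,T),\\
u(0,x)=u_0(x)&\text{in }(0,L),
\end{array}\right.
\end{equation}
and its linearization
\begin{equation}\label{LIN}
\left\{
\begin{array}{ll}
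y_t+My_x+\nu y_{xxx}=f&\text{in }(0,T)\times(0,L),\\
y(t,0)=v(t),\quad y(t,L)=y_x(t,L)=0&\text{in }(0,T),\\
y(0,x)=y_0(x)&\text{in }(0,L).
\end{array}\right.
\end{equation}
Only one control is used at a time. In the \emph{boundary} problem $f=0$. In the \emph{internal} problem $v=0$, and $f$ is supported in $\omega=(l_1,l_2)$ with $0<l_1<l_2<L$. Our question is the following.

\smallskip
\noindent\textit{For which times $T$, and which initial states, can the solution be brought to rest at time $T$ by controls that remain bounded as $\nu\to0$?}
\smallskip

For fixed $\nu$, null controllability near the origin is well understood. The boundary problem was solved by Rosier \cite{R04} and by Glass and Guerrero \cite{GG}. The internal problem was solved, for an arbitrary $\omega$, by Capistrano-Filho, Pazoto and Rosier \cite{CPR}. These nonlinear results are local, and they give no neighborhood that is independent of $\nu$.

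Uniform controllability was introduced by Coron and Guerrero \cite{CG} for the vanishing viscosity limit of a transport equation. They discovered that the transport time may not suffice, and the search for the right time has generated many works, for instance \cite{Glass,Lissy}. Nonlinear viscous equations were treated in \cite{GGB,Leautaud}.

For KdV with $M<0$, Glass and Guerrero \cite{GG,GG2} proved that the linear equation is uniformly controllable from the boundary when $T$ exceeds a large multiple of $L/|M|$. They also proved that the cost blows up when $T<L/|M|$. See \cite{CaG} for other boundary conditions. To our knowledge, two questions have remained open since \cite{GG}: the value of the minimal time, and whether the nonlinear equation is uniformly controllable at all, even for small data. We answer both.

Let $K(\nu,T)$ be the smallest constant such that every $y_0\in L^2(0,L)$ is driven to $0$ in time $T$, in \eqref{LIN} with $f=0$, by a control satisfying $\|v\|_{L^2(0,T)}\le K\|y_0\|_{L^2(0,L)}$. It is nonincreasing in $T$.

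\begin{theorem}\label{thmA}
\textup{(i)} Let $M<0$. For every $T>L/|M|$,
\begin{equation}\label{rate}
\lim_{\nu\to0}\sqrt\nu\,\log K(\nu,T)=\frac{2\sqrt{|M|}}{3\sqrt3}\,\big(3L-|M|T\big).
\end{equation}
In particular, $K(\nu,T)$ tends to $0$ exponentially if $T>3L/|M|$, and to $+\infty$ exponentially if $0<T<3L/|M|$.

\textup{(ii)} Let $M>0$. Then $K(\nu,T)\to+\infty$ for every $T>0$.
\end{theorem}

The minimal time is thus three times the transport time. The proof rests on a moment inequality showing that the boundary observation of any adjoint solution is essentially carried by the time interval $(0,L/|M|)$.

For the internal problem we take controls in $L^2(0,T;H^{-1}(0,L))$, the space used in \cite[Theorems 1.2 and 1.3]{CPR} for states in $L^2$. Let $K_\omega(\nu,T)$ be the corresponding cost, for controls supported in $[0,T]\times\omega$.

\begin{theorem}\label{thmB}
Let $M<0$ and
\[
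T_\omega=\frac{\max\{l_1,\,3(L-l_2)\}}{|M|}.
\]
As $\nu\to0$, the cost $K_\omega(\nu,T)$ remains bounded if $T>T_\omega$, and tends to $+\infty$ if $T<T_\omega$.
\end{theorem}

The part of the channel downstream of $\omega$ therefore requires its transport time, and the part upstream requires three times its transport time.

Our last result concerns the nonlinear system, for data that do not shrink with $\nu$.

\begin{theorem}\label{thmC}
There is an absolute constant $K_0$ with the following property. Let $M<0$ and $0\le m<\frac32|M|$, and assume that
\begin{equation}\label{hyp}
u_0\le m\ \text{ a.e. in }(0,L),\qquad\int_0^L\frac{u_0(x)^2}{L-x}\,dx<\infty,\qquad T\ge\frac{K_0L}{|M|-\frac23m}.
\end{equation}
Then, for all sufficiently small $\nu>0$, the solution $u\in C([0,T];L^2(0,L))\cap L^2(0,T;H^1(0,L))$ of \eqref{NL} can be driven to $u(T,\cdot)=0$ in each of the following ways:
\begin{enumerate}
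\item with $f=0$ and $\|v\|_{W^{1,\infty}(0,T)}\le e^{-L\sqrt{|M|/\nu}}$;
\item with $v=0$ and $f$ supported in $[0,T]\times\omega$, with $\|f\|_{L^\infty}\le e^{-L\sqrt{|M|/\nu}}$.
\end{enumerate}
\end{theorem}

The theorem applies to every $u_0\in H^1_0(0,L)$ with $\max u_0<\frac32|M|$. Such data may be arbitrarily large and may generate dispersive shocks. The control time does not depend on $\|u_0\|_{L^2}$ or on $\omega$. The quantity $M+\frac23m$ is the speed of the fastest solitons produced by a hump of height $m$, so the bound on $m$ says that all of them move to the left. We do not prove that this bound is necessary, and our $K_0$ is not optimal.

The viscous results \cite{GGB,Leautaud} use the maximum principle, which KdV lacks. We replace it by a weighted energy whose weight is built from the Lax pair \cite{Lax} of the solution itself. With this weight the cubic term in Kato's identity \cite{Kato} cancels exactly.

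Several ingredients have antecedents. Lemma \ref{moment} is an inequality of Bernstein type for model spaces; compare \cite{Dy}. To our recollection, a model space solution of the viscous problem of \cite{CG} has recently been announced. We have not consulted it and do not use it, but we claim no priority for bringing model spaces into this type of question. Solutions of the Lax equation are used for local smoothing on the line in \cite{BK,KV}, and for obstructions to controllability on an interval in \cite{ZL}. Section \ref{secloc} combines a quantitative form of the flatness method of \cite{MRRR} with a standard iteration in time (see \cite{Marbach}).

Section 2 contains the linear estimates. Theorems \ref{thmA} and \ref{thmB} are proved in Section 3, and Theorem \ref{thmC} in Section 4.

\section{Linear estimates}

We assume $M<0$ except in the proof of Theorem \ref{thmA}(ii). We write $\|\cdot\|$ for the $L^2$ norm in space, and $\la=1+|\lambda|$.

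\subsection{Scaling and energy estimates}
When $v=0$, multiplying \eqref{LIN} by $(L+x)y$ gives
\begin{equation}\label{en0}
\|y\|_{L^\infty(0,T;L^2)}+\sqrt\nu\,\|y_x\|_{L^2(0,T;L^2)}\le C\big(\|y_0\|+\nu^{-1/2}\|f\|_{L^2(0,T;H^{-1})}\big),
\end{equation}
with $C$ independent of $\nu$.

Measure $x$, $t$ and $u$ in the units $(\nu/|M|)^{1/2}$, $\nu^{1/2}|M|^{-3/2}$ and $|M|$. The uncontrolled equation becomes
\begin{equation}\label{kdv}
u_t-u_x+uu_x+u_{xxx}=0,\qquad u(t,0)=u(t,\ell)=u_x(t,\ell)=0,
\end{equation}
on $(0,\ell)$, and the control time becomes $\tau\ell$, where
\[
\ell=L\sqrt{|M|/\nu}\to\infty,\qquad\tau=|M|T/L.
\]
The cost $K$ is multiplied by $|M|^{1/2}$. We use these variables from now on, unless we say otherwise, and constants are independent of $\ell\ge1$.

The operator $A=-\partial_x^3+\partial_x$, with domain
\[
D(A)=\{y\in H^3(0,\ell);\ y(0)=y(\ell)=y'(\ell)=0\},
\]
generates a semigroup of contractions, as in \cite{R97}. Let $X_T=C([0,T];L^2)\cap L^2(0,T;H^1)$. The multipliers $y$ and $xy$ show that the solution of $y_t=Ay+g$, $y(0)=y_0$, satisfies
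\begin{equation}\label{en1}
\|y\|_{X_T}\le C\sqrt\ell\,\big(\|y_0\|+\|g\|_{L^1(0,T;L^2)}\big)
\end{equation}
for all $T$. When $g=0$, the multiplier $e^{2\beta x}y$ gives $\frac d{dt}\|e^{\beta x}y\|^2\le-2(\beta-\beta^3)\|e^{\beta x}y\|^2$. Hence
\begin{equation}\label{en2}
\|e^{tA}\|\le e^{\beta\ell-(\beta-\beta^3)t},\qquad0<\beta<1.
\end{equation}

\subsection{The characteristic function}
Let $s(x,\lambda)$ solve
\[
s_{xxx}-s_x=\lambda s,\qquad s(0)=s_x(0)=0,\quad s_{xx}(0)=1,
\]
and put $\Delta(\lambda)=s(\ell,\lambda)$. Both functions are entire in $\lambda$. When $\Delta(\lambda)\ne0$, direct verification gives
\begin{equation}\label{res}
\begin{gathered}
\big((\lambda-A)^{-1}y_0\big)(x)=\frac{F(\lambda)}{\Delta(\lambda)}\,s(\ell-x,\lambda)-\int_x^\ell s(x'-x,\lambda)y_0(x')\,dx',\\
F(\lambda)=\int_0^\ell s(x,\lambda)y_0(x)\,dx.
\end{gathered}
\end{equation}
Set
\[
a=\frac1{\sqrt3},\qquad\mu=\frac2{3\sqrt3},\qquad\text{so that}\quad r^3-r+\mu=(r-a)^2(r+2a),\quad 2a=3\mu.
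\]
The function $s(x,\lambda)$ is the second divided difference of $r\mapsto e^{rx}$ at the three roots of $r^3-r=\lambda$. Let $r_*(\lambda)$ be the largest real part of these roots. The Hermite--Genocchi formula gives, for $x\ge0$,
\begin{equation}\label{sb}
|\partial_x^js(x,\lambda)|\le C_j(1+x)^2\la^{j/3}e^{xr_*(\lambda)}.
\end{equation}
The roots are bounded in modulus by the number $\rho\ge1$ such that $\rho^3-\rho=|\lambda|$. This is a concave function of $|\lambda|$, with value $2a$ and slope $1/3$ at $|\lambda|=\mu$. Therefore
\begin{equation}\label{rb}
r_*(\lambda)\le3\mu+\tfrac13(|\lambda|-\mu),\qquad r_*(\lambda)\le1+|\lambda|^{1/3}.
\end{equation}

For $0<\varepsilon\le\mu/2$, let $\Omega_\varepsilon$ be the closed sector $|\arg(\lambda+\mu-\varepsilon)|\le3\pi/4$, and let $\Gamma_\varepsilon$ be its boundary, oriented upwards.

\begin{lemma}\label{roots}
For $\lambda\in\Omega_\varepsilon$, exactly one root $r(\lambda)$ has real part $r_*(\lambda)$. It is holomorphic in $\lambda$, and
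\begin{equation}\label{gap}
\re r\ge a+c_0\sqrt\varepsilon,\qquad\re r\ge c_0\la^{1/3},
\end{equation}
where $c_0>0$ is independent of $\varepsilon$. Moreover, uniformly in $\Omega_\varepsilon$,
\begin{equation}\label{asy}
\Delta(\lambda)=\frac{e^{r\ell}}{3r^2-1}\big(1+O(e^{-c_\varepsilon\ell})\big).
\end{equation}
Finally, $|\Delta'/\Delta|\le\ell/2+C$ on $i\R$ for large $\ell$.
\end{lemma}

\begin{proof}
The roots have sum $0$, and their squares have sum $2$. Suppose that two of them share the maximal real part $\alpha$. Then $\alpha>0$, and the imaginary part of the second relation shows that the roots are $\alpha\pm i\beta$ and $-2\alpha$. It follows that
\begin{equation}\label{cut}
3\alpha^2=1+\beta^2,\qquad\lambda=-2\alpha(\alpha^2+\beta^2)\le-\mu.
\end{equation}
Off the ray $(-\infty,-\mu]$, the dominant root is therefore unique, simple and holomorphic. There $\re r>a$, by the Gauss--Lucas theorem.

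We have $r-a\sim((\lambda+\mu)/3a)^{1/2}$ near $-\mu$, and $r\sim\lambda^{1/3}$ at infinity, in the sector $|\arg(\lambda+\mu)|\le3\pi/4$. Since $|\lambda+\mu|\ge\varepsilon/\sqrt2$ in $\Omega_\varepsilon$, this gives \eqref{gap}. In the same way, the other two roots $r_2,r_3$ satisfy $\re(r-r_j)\ge c_\varepsilon\la^{1/3}$ in $\Omega_\varepsilon$. The difference $\Delta-e^{r\ell}/(3r^2-1)$ is the divided difference of $\zeta\mapsto e^{\zeta\ell}/(\zeta-r)$ at $r_2,r_3$. Bounding the derivative of this function on the segment $[r_2,r_3]$ gives \eqref{asy}.

If $\lambda=i(k^3+k)$ with $k\in\R$, then $r=ik/2+(1+3k^2/4)^{1/2}$. Thus $|r|\ge1$ and $|r'(\lambda)|=|3r^2-1|^{-1}\le1/2$. The last assertion follows by differentiating the logarithm of \eqref{asy}, using Cauchy's estimate for the error term.
\end{proof}

From now on $\ell$ is large, depending on $\varepsilon$. By \eqref{sb} and \eqref{asy},
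\begin{equation}\label{ratio}
\left|\frac{\partial_x^j\,s(\ell-x,\lambda)}{\Delta(\lambda)}\right|\le C_j\,\ell^2\la^{(j+2)/3}e^{-x\re r(\lambda)},\qquad\lambda\in\Omega_\varepsilon,\quad0\le x\le\ell.
\end{equation}

\begin{lemma}\label{deform}
Let $H$ be holomorphic near the closed region between $\Gamma_\varepsilon$ and $i\R$, with $|H(\lambda)|\le Ce^{C|\lambda|^{1/3}}$ there. Assume that $H(i\xi)=\int_\R h(t)e^{-i\xi t}dt$, with $h\in L^2(\R)$. Then
\[
h(t)=\frac1{2\pi i}\int_{\Gamma_\varepsilon}e^{\lambda t}H(\lambda)\,d\lambda\qquad\text{for a.e. }t>0.
\]
\end{lemma}

\begin{proof}
Let $\theta$ be of Gevrey class $2$, with compact support in $(0,\infty)$. Then $\check\theta(\lambda)=\int\theta(t)e^{\lambda t}dt$ is $O(e^{-c|\lambda|^{1/2}})$ for $\re\lambda\le0$. By Parseval's formula, $2\pi i\int\theta h=\int_{i\R}\check\theta H$, and the contour can be moved to $\Gamma_\varepsilon$. Such functions $\theta$ are dense in $C_c(0,\infty)$.
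\end{proof}

We apply the vector-valued form of this lemma to \eqref{res}, which is legitimate by \eqref{en2}. The last term of the resolvent is entire of order $1/3$ and does not contribute. We obtain
\begin{equation}\label{rep}
(e^{tA}y_0)(x)=\frac1{2\pi i}\int_{\Gamma_\varepsilon}e^{\lambda t}F(\lambda)\frac{s(\ell-x,\lambda)}{\Delta(\lambda)}\,d\lambda,\qquad t>0.
\end{equation}

Finally, let $\lambda=-\mu+\varepsilon+\sigma e^{\pm3\pi i/4}\in\Gamma_\varepsilon$ and $\tau\ge1$. Then $|\lambda|\le\mu+\sigma$, and \eqref{rb} gives
\[
\tau\re\lambda+r_*(-\lambda)\le\mu(3-\tau)+\tau\varepsilon-\sigma/3.
\]
Together with \eqref{sb}, \eqref{gap} and \eqref{ratio}, this yields
\begin{equation}\label{star}
\int_{\Gamma_\varepsilon}\left|e^{\lambda\tau\ell}\Delta(-\lambda)\frac{s(\ell-x,\lambda)}{\Delta(\lambda)}\right||d\lambda|\le C\ell^4e^{\ell(\mu(3-\tau)+\tau\varepsilon)}\,e^{-(a+c_0\sqrt\varepsilon)x}.
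\end{equation}

\section{Uniform controllability of the linear system}

\subsection{Boundary control}
For $\varphi_0\in D(A^2)$, let $\varphi(t)=e^{tA}\varphi_0$ and $h(t)=\varphi_{xx}(t,\ell)$. The adjoint system is obtained from the direct one by reversing both $t$ and $x$. Solutions with $v\in L^2(0,T)$ are defined by transposition (see \cite{GG}):
\begin{equation}\label{dual}
\langle y(T),\varphi_0(\ell-\cdot)\rangle=\int_0^\ell y_0(x)\varphi(T,\ell-x)\,dx+\int_0^Tv(t)h(T-t)\,dt.
\end{equation}
By the usual duality argument \cite[Section 2.3]{Coron}, the rescaled cost $\widetilde K$ is the best constant in
\begin{equation}\label{obs}
\|\varphi(\tau\ell)\|\le\widetilde K\,\|h\|_{L^2(0,\tau\ell)},\qquad\varphi_0\in D(A^2).
\end{equation}
Thus \eqref{rate} is equivalent to $\ell^{-1}\log\widetilde K\to\mu(3-\tau)$ for $\tau>1$.

\subsubsection{Localization of the observation in time}
Let $F$ be associated with $\varphi_0$ as in \eqref{res}.

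\begin{lemma}\label{moment}
For large $\ell$,
\begin{equation}\label{mom}
\int_0^\infty t|h(t)|^2dt\le(\ell+C)\int_0^\infty|h(t)|^2dt,
\end{equation}
and
\begin{equation}\label{Fb}
|F(\lambda)|\le\frac{|\Delta(-\lambda)|}{\sqrt{2|\re\lambda|}}\,\|h\|_{L^2(0,\infty)}\qquad\text{for }\re\lambda<0.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{en2}, $h$ and $h'$ decay exponentially. By \eqref{res}, the Laplace transform of $h$ is $\hat h=F/\Delta$, and it is $O(\la^{-1})$ on $i\R$. Put
\[
G(\lambda)=F(\lambda)/\Delta(-\lambda).
\]
By Lemma \ref{roots}, $G$ is holomorphic for $\re\lambda\le0$, with growth at most $e^{C|\lambda|^{1/3}}$. Since $\Delta(-i\xi)=\overline{\Delta(i\xi)}$,
\[
G(i\xi)=e^{2i\vartheta(\xi)}\hat h(i\xi),\qquad\vartheta(\xi)=\arg\Delta(i\xi),\qquad|\vartheta'|\le\ell/2+C.
\]
The Phragm\'en--Lindel\"of principle shows that $(1-\lambda)G$ is bounded in the left half-plane. By the Paley--Wiener theorem, $G(\lambda)=\int_{-\infty}^0e^{-\lambda t}g(t)\,dt$ for some $g$ with $\|g\|_{L^2}=\|h\|_{L^2}$. The Cauchy--Schwarz inequality gives \eqref{Fb}.

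Next, $i\partial_\xi G=e^{2i\vartheta}(i\partial_\xi\hat h-2\vartheta'\hat h)$ belongs to $L^2(\R)$. Plancherel's formula gives
\[
0\ge\int_{-\infty}^0t|g|^2dt=\int_0^\infty t|h|^2dt-\frac1{2\pi}\int_\R2\vartheta'(\xi)|\hat h(i\xi)|^2d\xi,
\]
and \eqref{mom} follows.
\end{proof}

\subsubsection{Proof of Theorem \ref{thmA}}
Fix $\tau>1$ and a small $\varepsilon>0$, and write $T=\tau\ell$.

\smallskip\noindent
{\sc Step 1. Upper bound.}
By \eqref{mom},
\[
\int_T^\infty|h|^2dt\le\frac{\ell+C}{\tau\ell}\int_0^\infty|h|^2dt.
\]
Hence $\|h\|_{L^2(0,\infty)}\le C_\tau\|h\|_{L^2(0,T)}$ for large $\ell$. Inserting \eqref{Fb} into \eqref{rep} and using \eqref{star}, we get
\[
\|\varphi(T)\|\le C_\tau\ell^4e^{\ell(\mu(3-\tau)+\tau\varepsilon)}\|h\|_{L^2(0,T)}.
\]
Since $\varepsilon$ is arbitrary, $\limsup\ell^{-1}\log\widetilde K\le\mu(3-\tau)$.

\smallskip\noindent
{\sc Step 2. A solution with bounded observation.}
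For $t>0$, define
\[
\psi(t,x)=\frac1{2\pi i}\int_{\Gamma_\varepsilon}e^{\lambda t}\,\frac{\Delta(-\lambda)}{\lambda-1}\,\frac{s(\ell-x,\lambda)}{\Delta(\lambda)}\,d\lambda.
\]
This function is real and smooth, solves $\psi_t-\psi_x+\psi_{xxx}=0$, and satisfies $\psi=\psi_x=0$ at $x=\ell$. At $x=0$ the integrand is holomorphic to the left of $\Gamma_\varepsilon$, so $\psi(t,0)=0$. Hence $\varphi(t)=\psi(t+1)$ is admissible in \eqref{obs}.

The function $\Delta(-\lambda)/((\lambda-1)\Delta(\lambda))$ has modulus $|\lambda-1|^{-1}$ on $i\R$. Lemma \ref{deform} and Plancherel's formula therefore give
\begin{equation}\label{hb}
\|\psi_{xx}(\cdot,\ell)\|_{L^2(0,\infty)}\le1.
\end{equation}

\smallskip\noindent
{\sc Step 3. Lower bound.}
With the parametrization \eqref{cut},
\[
(9\alpha^2+\beta^2)\Delta(\lambda)=e^{\alpha\ell}\Big(\frac{3\alpha}\beta\sin\beta\ell-\cos\beta\ell\Big)+e^{-2\alpha\ell}.
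\]
This is positive for $\beta\ell=\pi$ and negative for $\beta\ell=2\pi$. So $\Delta$ has a real zero $-\mu_1$ with
\[
\mu\le\mu_1=\mu+O(\ell^{-2}),\qquad r_*(-\mu_1)=a+O(\ell^{-2}).
\]
In particular $|s(x,-\mu_1)|\le C\ell^2e^{ax}$ on $[0,\ell]$. Integration by parts gives
\[
\int_0^\ell s(\ell-x,\lambda)s(x,-\mu_1)\,dx=\frac{\Delta(\lambda)}{\lambda+\mu_1}.
\]
By the residue theorem,
\[
I:=\int_0^\ell\psi(T+1,x)s(x,-\mu_1)\,dx=-\frac{e^{-\mu_1(T+1)}\Delta(\mu_1)}{1+\mu_1}.
\]
Since $r(\mu_1)\ge2a=3\mu$, formula \eqref{asy} shows that $|I|\ge c\,e^{\ell\mu(3-\tau)}$.

Put $\delta=2\tau\sqrt\varepsilon/c_0$. By \eqref{star}, applied with $\tau+1/\ell$ in place of $\tau$, the region $x\ge\delta\ell$ contributes at most $C\ell^7e^{\ell\mu(3-\tau)}e^{-\tau\varepsilon\ell}$ to $I$. This is less than $|I|/2$ for large $\ell$. The region $x\le\delta\ell$ contributes at most $C\ell^3e^{a\delta\ell}\|\psi(T+1)\|$. Combining these bounds with \eqref{hb}, we find
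\[
\widetilde K\ge\|\psi(T+1)\|\ge c\,\ell^{-3}e^{\ell(\mu(3-\tau)-a\delta)}.
\]
Letting $\ell\to\infty$ and then $\varepsilon\to0$ proves \eqref{rate}. The blow-up for $T\le L/|M|$ follows because $K$ is nonincreasing in $T$.

\smallskip\noindent
{\sc Step 4. The case $M>0$.}
Now \eqref{obs} holds with $A$ replaced by $A_+=-\partial_x^3-\partial_x$, which also generates contractions. Complex solutions may be used. The group velocity vanishes at the wave number $a$, so we set
\[
q(x)=\ell^{-1/2}e^{iax}g(x/\ell),\qquad g\in C_c^\infty(0,1),\quad\|g\|=1.
\]
Then $A_+q=-i\mu q+p$, with $\|p\|+\|A_+p\|=O(\ell^{-2})$. By Duhamel's formula, $e^{tA_+}q-e^{-i\mu t}q=O(\ell^{-1})$ in the graph norm of $A_+$ for $t\le\tau\ell$, whatever the value of $\tau>0$. The graph norm controls the $H^3$ norm uniformly for $\ell\ge1$. For $\varphi=e^{tA_+}q$ we deduce that $\|\varphi(\tau\ell)\|\to1$ and $\|h\|_{L^2(0,\tau\ell)}=O(\ell^{-1/2})$. Thus $\widetilde K\to\infty$.\qed

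\subsection{Internal control: proof of Theorem \ref{thmB}}
In this subsection we use the original variables.

\smallskip\noindent
{\sc Step 1. The case $|M|T<l_1$.}
Take a nonzero $y_0\in C_c^\infty(|M|T,l_1)$, and let $f$ drive it to $0$. For $0\le t\le T$, the function $\phi(t,x)=y_0(x+|M|t)$ is supported in $(0,l_1)$. Testing \eqref{LIN} with $\phi$ gives
\[
0=\|y_0\|^2+\nu\int_0^T\!\!\int_0^Ly\,\phi_{xxx}\,dx\,dt.
\]
By \eqref{en0}, this forces $\|f\|_{L^2(0,T;H^{-1})}\ge c\nu^{-1/2}$ for small $\nu$.

\smallskip\noindent
{\sc Step 2. The case $|M|T<3(L-l_2)$.}
Choose $l\in(l_2,L)$ with $|M|T<3(L-l)$. Extend a datum $y_0\in L^2(l,L)$ by zero, and drive it to $0$ with an internal control. The restriction of $y$ to $(l,L)$ solves the boundary control problem on that interval, with $v=y(\cdot,l)$. Indeed, \eqref{dual} holds for smooth data and passes to the limit by \eqref{en0}. The same estimate gives
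\[
\|v\|_{L^2(0,T)}\le C\nu^{-1}(1+K_\omega)\|y_0\|.
\]
Theorem \ref{thmA} on $(l,L)$ shows that $K_\omega$ grows exponentially.

\smallskip\noindent
{\sc Step 3. The case $T>T_\omega$.}
Choose $l_1<l_1'<l_2'<l_2$ such that $l_1'<|M|T$ and $3(L-l_2')<|M|T$. Let $\zeta_1$ be smooth, equal to $1$ near $[0,l_1]$ and supported in $[0,l_1')$. Let $\zeta_2$ be smooth, equal to $1$ near $[l_2,L]$ and supported in $(l_2',L]$. We construct three solutions of the homogeneous equation with initial value $y_0$.

On $(0,l_1')$ we alternate forward and backward solutions, as in Russell's principle. Let $E$ be the free evolution over time $T$ on this interval. By \eqref{en2} with a small fixed $\beta$, we have $\|E\|\le1/2$ for small $\nu$. Put $p=(I-E^*E)^{-1}y_0$. Let $y^1$ be the free solution issued from $p$, minus the solution of the adjoint system with final value $Ep$. The adjoint solution satisfies the same equation and vanishes at $x=0$. Therefore
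\[
y^1(t,0)=0,\qquad y^1(0)=y_0,\qquad y^1(T)=0.
\]

On $(l_2',L)$, let $y^2$ be the null controlled solution given by Theorem \ref{thmA}. It is the sum of a free solution and of the response to an exponentially small boundary control $v$. In the variables of Section 2, this response has Laplace transform $\hat v(\lambda)s(\ell-x,\lambda)/\Delta(\lambda)$. By \eqref{gap} and \eqref{ratio} on $i\R$, it is smooth on the support of $\zeta_2$, and its derivatives there are exponentially small.

Finally, let $y^3$ be the free solution on $(0,L)$, and put
\[
y=\zeta_1y^1+\zeta_2y^2+(1-t/T)(1-\zeta_1-\zeta_2)y^3.
\]
Then $y(0)=y_0$, $y(T)=0$, and $y$ satisfies the homogeneous boundary conditions. The function $f=y_t+My_x+\nu y_{xxx}$ is supported in $[0,T]\times\omega$. By \eqref{en0}, both $y^j$ and $\sqrt\nu\,y^j_x$ are $O(\|y_0\|)$ in $L^2$ on the support of the corresponding cut-off. Since
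\[
[M\partial_x+\nu\partial_x^3,\zeta]w=3\nu(\zeta'w_x)_x+(M\zeta'+\nu\zeta''')w,
\]
we obtain $\|f\|_{L^2(0,T;H^{-1})}\le C\|y_0\|$, uniformly in $\nu$.\qed

\section{Uniform controllability of the nonlinear system}

We return to the rescaled variables. The solution first evolves freely until it is exponentially small in $\ell$, and it is then steered exactly to zero.

Problem \eqref{kdv} is globally well posed in $X_T$ for data in $L^2$, with continuous dependence, and its solutions are smooth for data in $C_c^\infty(0,\ell)$. This follows from \cite{BSZ} applied to $u-2$, which solves the equation considered there with constant boundary data. The norm $\|u(t)\|$ is nonincreasing.

\subsection{Decay of large solutions}

\begin{proposition}\label{decay}
Let $0\le m<3/2$, $\gamma=1-2m/3$ and $\kappa_1=\sqrt{\gamma/8}$. There is $\delta_0=\delta_0(m)\in(0,1)$ with the following property. If $\ell\ge5$, $u_0\le m$ a.e., and
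\[
\delta:=\int_0^\ell u_0(x)^2\,\frac{e^{-\kappa_1(\ell-x)}}{\ell-x}\,dx<\delta_0,
\]
then the solution of \eqref{kdv} satisfies
\[
\|u(t+1)\|\le2e^{\ell-\gamma t/12}\qquad\text{for }t\ge24\ell/\gamma.
\]
\end{proposition}

By approximation, we may assume that $u_0\in C_c^\infty(0,\ell)$. Define $\kappa>0$ and $b$ by
\[
\kappa^2=\frac18+\frac m{12},\qquad b=1-4\kappa^2=\frac\gamma2.
\]
Then $1/8\le\kappa^2<1/4$ and $\kappa^2-m/6=\kappa_1^2$. At each time we consider the equation
\begin{equation}\label{schr}
w_{xx}=(\kappa^2-u/6)\,w.
\end{equation}
Let $\chi$ and $\eta$ be its solutions with $(\chi,\chi_x)=(0,-1)$ and $(\eta,\eta_x)=(1,0)$ at $x=\ell$. As long as $\chi>0$ on $[0,\ell)$, we put
\[
\Phi=\int_0^x\chi^{-2}dx',\qquad\Psi=\chi\Phi,\qquad n=\Psi_x(t,\ell),\qquad B=\chi(t,0),\qquad U=\frac u\chi.
\]
The function $\Psi$ solves \eqref{schr}, with $\Psi(t,0)=0$, $\Psi_x(t,0)=1/B$ and $\Psi(t,\ell)=1$. Hence $\eta=\Psi+n\chi$. The function $U$ is smooth on $[0,\ell]$ and vanishes at both ends. Our weighted energy is
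\[
\cL(t)=\int_0^\ell\Phi u^2dx=\int_0^\ell\Psi Uu\,dx.
\]

\begin{lemma}\label{ident}
As long as $\chi>0$ on $[0,\ell)$,
\begin{gather}
\cL'=-\int_0^\ell\Big[2U_x^2+2\kappa^2U^2+\Big(U_x-\frac{\chi_x}\chi U\Big)^2\Big]dx-b\int_0^\ell\big(\Phi^2+2n\Phi+B^{-2}\big)u^2dx,\label{vir}\\
n'=b\big(\kappa^2-n^2+B^{-2}\big)+\tfrac16u_{xx}(t,\ell).\label{ric}
\end{gather}
\end{lemma}

\begin{proof}
Let
\[
Dw=w_t+(u/3-b)w_x-u_xw/6.
\]
If $w(t,\cdot)$ solves \eqref{schr} for all $t$, differentiation gives
\[
\big(\partial_x^2-\kappa^2+u/6\big)Dw=-\tfrac16\,(u_t-u_x+uu_x+u_{xxx})\,w=0.
\]
So $Dw$ solves \eqref{schr} too. Since $u=u_x=0$ at $x=\ell$, the Cauchy data of $D\chi$ there are $(b,0)$. Thus $D\chi=b\eta=b(\Phi+n)\chi$, which can be written as
\[
(\chi^{-2})_t+\big((u/3-b)\chi^{-2}\big)_x=-2b(\Phi+n)\Phi_x.
\]
Integrating from $0$ to $x$, we get
\begin{equation}\label{Phit}
\Phi_t=-(u/3-b)\Phi_x-b\big(\Phi^2+2n\Phi+B^{-2}\big).
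\end{equation}
On the other hand, $(u^2)_t+Q_x=0$, where $Q=2uu_{xx}-u_x^2-u^2+\frac23u^3$. The product $\Phi Q$ vanishes at $x=0$. It also vanishes at $x=\ell$, where $\Phi=O((\ell-x)^{-1})$ and $Q=O((\ell-x)^2)$. Hence
\[
\cL'=\int_0^\ell\frac{Q-(u/3-b)u^2}{\chi^2}\,dx-b\int_0^\ell\big(\Phi^2+2n\Phi+B^{-2}\big)u^2dx.
\]
Substitute $u=\chi U$ in the derivatives of $u$, and use \eqref{schr}. The cubic terms cancel, and we are left with
\[
\frac{2uu_{xx}-u_x^2+\frac13u^3-4\kappa^2u^2}{\chi^2}=2UU_{xx}-\Big(U_x-\frac{\chi_x}\chi U\Big)^2-2\kappa^2U^2.
\]
An integration by parts gives \eqref{vir}.

Next, $D\Psi$ equals $-b/B$ at $x=0$ and $-bn$ at $x=\ell$. Therefore $D\Psi=-bn\Psi-bB^{-2}\chi$. Taking the $x$-derivative at $x=\ell$, we find
\[
n'-b\kappa^2-\tfrac16u_{xx}(t,\ell)=-bn^2+bB^{-2},
\]
which is \eqref{ric}.
\end{proof}

The weight $\Phi$ depends on the solution, and it could in principle degenerate. The next lemma rules this out when $\cL$ is small.

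\begin{lemma}\label{taylor}
Let $1\le d\le\ell$ and $R_d=2de^{d/2}$. If $\chi>0$ on $[0,\ell)$ and $\cL\le R_d^{-4}$, then
\[
\chi<R_d\quad\text{and}\quad\Phi\ge R_d^{-2}(x-\ell+d)\qquad\text{on }[\ell-d,\ell).
\]
\end{lemma}

\begin{proof}
Write $R=R_d$. Suppose that $\chi$ reaches $R$ in $[\ell-d,\ell]$, and let $x_*$ be the largest point where it does. Then $\Phi(x)\ge(x-x_*)/R^2$ for $x>x_*$. By variation of constants,
\[
R=\frac{\sinh\kappa(\ell-x_*)}\kappa-\frac16\int_{x_*}^\ell\frac{\sinh\kappa(x-x_*)}\kappa\,u\chi\,dx\le\frac R2+\frac{Re^{d/2}}6\int_{x_*}^\ell(x-x_*)|u|\,dx.
\]
By the Cauchy--Schwarz inequality, the last integral is at most $dR\sqrt\cL$. Hence $1\le\frac12+\frac1{12}R^2\sqrt\cL$, a contradiction. The bound on $\Phi$ follows from the bound on $\chi$.
\end{proof}

\noindent{\em Proof of Proposition \ref{decay}.}

\smallskip\noindent
{\sc Step 1. The initial time.}
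At $t=0$, the coefficient in \eqref{schr} is at least $\kappa_1^2$. It follows that $\chi\ge\ell-x$ and $\Psi_x/\Psi\ge\kappa_1$, whence $\Psi\le e^{-\kappa_1(\ell-x)}$. Since $\Phi=\Psi/\chi$, we get $\cL(0)\le\delta$. Multiplying the equation for $\Psi$ by $\sinh\kappa x/\sinh\kappa\ell$ and integrating, we also get
\[
n(0)=\kappa\coth\kappa\ell-\frac16\int_0^\ell u_0\Psi\,\frac{\sinh\kappa x}{\sinh\kappa\ell}\,dx\ge\kappa-\frac{\sqrt\delta}{6\kappa_1}.
\]
So $n(0)\ge7\kappa/8$ if $\delta_0$ is small.

\smallskip\noindent
{\sc Step 2. Continuation.}
Let $[0,t_*)$ be the maximal interval on which
\begin{equation}\label{boot}
\chi>0\ \text{ in }[0,\ell),\qquad n>\kappa/2.
\end{equation}
On this interval, \eqref{vir} and the inequality $b\kappa\ge\gamma/6$ give
\begin{equation}\label{Ldec}
\cL'\le-\tfrac14\|U\|^2-\tfrac\gamma6\cL,\qquad\cL(t)\le\delta e^{-\gamma t/6}.
\end{equation}
Assume $\delta_0\le R_1^{-4}$. Lemma \ref{taylor} with $d=1$ then yields
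\[
\int_0^\ell(x-\ell+1)_+\,u^2dx\le C\delta.
\]
Let $\zeta=(x-\ell+1)_+^4$ and $\tilde n=n+\frac16\int\zeta u\,dx$. We have
\[
\frac d{dt}\int_0^\ell\zeta u\,dx=-u_{xx}(t,\ell)+\int_0^\ell\Big((\zeta'''-\zeta')u+\frac12\zeta'u^2\Big)dx.
\]
Thus the boundary term in \eqref{ric} disappears from $\tilde n'$, and there is an absolute constant $C_1$ such that
\[
|\tilde n-n|\le C_1\sqrt\delta,\qquad\tilde n'\ge b(\kappa^2-n^2)-C_1\sqrt\delta.
\]
Choose $\delta_0$ so that $C_1\sqrt{\delta_0}<\min(\kappa/16,\,b\kappa^2/3)$. Then $\tilde n(0)>3\kappa/4$. If $\tilde n=3\kappa/4$ at some time, then $0<n\le13\kappa/16$ at that time, and so $\tilde n'>0$. Consequently $\tilde n>3\kappa/4$ and $n\ge11\kappa/16$ on $[0,t_*)$.

Suppose that $t_*<\infty$. Then $\chi(t_*,\cdot)$ is a nonnegative nontrivial solution of \eqref{schr}, hence positive in $(0,\ell)$. If $\chi(t_*,0)=0$, then $\chi_x(t_*,0)>0$, and the identity $\eta_x\chi-\eta\chi_x=1$ gives $\eta(t_*,0)<0$. In that case $n=\eta(t,0)/\chi(t,0)\to-\infty$ as $t\uparrow t_*$, which is impossible. So \eqref{boot} holds at $t_*$, and by continuity slightly beyond it. This contradiction shows that $t_*=\infty$.

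\smallskip\noindent
{\sc Step 3. Conclusion.}
For $t\ge24\ell/\gamma$ we have $\cL(t)\le e^{-4\ell}\le R_\ell^{-4}$, because $R_\ell\le e^\ell$ when $\ell\ge5$. By Lemma \ref{taylor}, $\chi\le e^\ell$ on $[0,\ell]$. Using \eqref{Ldec} and the monotonicity of $\|u\|$, we conclude that
\[
\|u(t+1)\|^2\le e^{2\ell}\int_t^{t+1}\|U\|^2dt'\le4e^{2\ell}\cL(t)\le4e^{2\ell-\gamma t/6}.\qed
\]

\subsection{Null controllability of exponentially small states}\label{secloc}
Here $\omega$ is any subinterval of $(0,\ell)$ of length at least $1$. The \emph{size} of a control means $\|v\|_{W^{1,\infty}}$ in the boundary problem and $\|f\|_{L^\infty}$ in the internal problem.

\begin{lemma}\label{flat}
There is an absolute constant $C_0\ge1$ such that the following holds for large $\ell$. Let $0<T\le\ell$ and $N=\ell^{3/2}T^{-1/2}$. In either problem, every $y_0\in L^2(0,\ell)$ is driven to $0$ in time $T$, for the linear equation, by a smooth control supported in $T/3\le t\le2T/3$. The size of the control and the $X_T$ norm of the solution are at most $e^{C_0N}\|y_0\|$.
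\end{lemma}

\begin{proof}
Note that $N\ge\ell$ and $1/T\le N^2$. Powers of $\ell$, $N$ and $1/T$ can therefore be absorbed in $e^{CN}$. Let $y=e^{tA}y_0$ and $Y=(y,y_x,y_{xx})$.

We use \eqref{rep} with $\varepsilon=\mu/2$. On that contour $\re\lambda\le-c|\lambda|$. By Young's inequality, $C\ell|\lambda|^{1/3}\le c|\lambda|T/12+C'N$. Hence \eqref{sb}, \eqref{rb} and \eqref{ratio} give, for $t\ge T/6$ and $k\ge0$,
\begin{equation}\label{an}
\sup_x|\partial_t^kY(t,x)|\le e^{CN}(C/T)^kk!\,\|y_0\|.
\end{equation}
Put
\[
M_k=T^{-k}\prod_{j=1}^k\Big(N+\frac{j^2}N\Big).
\]
Then $k!\,T^{-k}\le M_k$ and $M_jM_{k-j}\le M_k$. Also $\sum_{j\ge1}(N+j^2/N)^{-1}\le\pi/2$. By infinite convolution \cite[Theorem 1.3.5]{H}, there is a smooth function $\theta$ such that
\[
\theta=1\text{ for }t\le T/3,\qquad\theta=0\text{ for }t\ge2T/3,\qquad|\theta^{(k)}|\le C^kM_k.
\]
Leibniz' rule and \eqref{an} give $|\partial_t^k(\theta Y)|\le e^{CN}C^kM_k\|y_0\|$ for $t\ge T/6$.

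Write the linear equation as $Y_x=(P_0+P_1\partial_t)Y$, with constant matrices $P_0,P_1$, and expand
\[
e^{x(P_0+\lambda P_1)}=\sum_{k\ge0}E_k(x)\lambda^k.
\]
For $|x|\le\ell$, the left side is bounded by $e^{C\ell\la^{1/3}}$. Cauchy's estimate on the circle $|\lambda|=(k/\ell)^3$ gives $|E_k(x)|\le e^{C\ell}(C\ell/k)^{3k}$ for $k\ge1$, and $|E_0(x)|\le e^{C\ell}$. For $x_0\in\{0,\ell\}$ and $t\ge T/6$, define
\[
Y^{x_0}(t,x)=\sum_{k\ge0}E_k(x-x_0)\,\partial_t^k\big(\theta(t)Y(t,x_0)\big).
\]
For $k\ge1$, the $k$-th term is bounded by
\[
e^{CN}C^k\Big(\frac{N^3}{k^3}+\frac Nk\Big)^k\|y_0\|.
\]
The sum is therefore at most $e^{CN}\|y_0\|$, with a larger $C$. The same argument applies to any fixed number of derivatives.

The first component $y^{x_0}$ of $Y^{x_0}$ is thus a smooth solution of the linear equation. Its Cauchy data at $x_0$ are $\theta Y(\cdot,x_0)$, and it vanishes for $t\ge2T/3$. For $T/6\le t\le T/3$ it coincides with $y$, as one sees by integrating the power series term by term in \eqref{rep}. We extend it by $y$ to earlier times.

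For the boundary problem we take the solution $y^\ell$, with $v=y^\ell(\cdot,0)$. For the internal problem we take $\zeta y^\ell+(1-\zeta)y^0$, where $\zeta$ passes from $0$ to $1$ inside $\omega$ with derivatives bounded by absolute constants. The control is then $f=[\partial_x^3-\partial_x,\zeta](y^\ell-y^0)$. The bounds follow from the estimates above and, for $t\le T/3$, from \eqref{en1}.
\end{proof}

\begin{proposition}\label{local}
If $C_0$ is chosen large enough, then for large $\ell$ every $u_0$ with $\|u_0\|\le e^{-9C_0\ell}$ is driven to $0$ in time $\ell$ for the nonlinear equation. In either problem, the control has size at most $e^{-5\ell}$.
\end{proposition}

\begin{proof}
Let $T\le\ell$, and assume that $\|u_0\|\le e^{-6C_0N}$. Let $y$ be the controlled linear solution of Lemma \ref{flat} issued from $u_0$. We seek a nonlinear solution with the same control, in the form $u=y+z$, where
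\[
z_t=Az-(y+z)(y+z)_x,\qquad z(0)=0.
\]
We have $\|w\tilde w_x\|_{L^1(0,T;L^2)}\le C\|w\|_{X_T}\|\tilde w\|_{X_T}$. By \eqref{en1} and the contraction principle, there is a solution with
\[
\|z\|_{X_T}\le C\sqrt\ell\,\|y\|_{X_T}^2\le e^{3C_0N}\|u_0\|^2.
\]
Since $u(T)=z(T)$, it follows that
\[
\|u(T)\|\le e^{-9C_0N}\le e^{-6C_0\sqrt2N}.
\]
We can therefore repeat the construction on an interval of length $T/2$, for which $N$ becomes $\sqrt2N$.

Use successive intervals of lengths $2^{-j}\ell$ for $j\ge1$, and put $N_j=2^{j/2}\ell$. The assumption on $u_0$ starts the induction. On the $j$-th interval, the control has size at most $e^{-5C_0N_j}$ and vanishes near the endpoints. The solution there has norm at most $2e^{-5C_0N_j}$. The concatenated solution belongs to $X_\ell$ and vanishes at $t=\ell$.
\end{proof}

\subsection{Proof of Theorem \ref{thmC}}
After rescaling, the datum is bounded above by $m/|M|<3/2$, and $\gamma=1-2m/(3|M|)$. In terms of the original datum, the quantity $\delta$ of Proposition \ref{decay} is
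\[
\delta=\frac1{M^2}\int_0^L\frac{u_0(x)^2}{L-x}\,e^{-\kappa_1(L-x)\sqrt{|M|/\nu}}\,dx.
\]
By \eqref{hyp} and dominated convergence, $\delta\to0$ as $\nu\to0$. Proposition \ref{decay} therefore applies for small $\nu$.

Set $t_1=12(9C_0+2)\ell/\gamma$, and use no control until time $t_1+1$. Then
\[
\|u(t_1+1)\|\le2e^{-(9C_0+1)\ell}\le e^{-9C_0\ell}.
\]
For small $\nu$, the rescaled control region has length at least $1$. By Proposition \ref{local}, the solution is brought to $0$ at time
\[
t_1+1+\ell\le K_0\ell/\gamma,\qquad K_0=108C_0+26.
\]
After that time we take the control to be zero.

In the original variables, the time $K_0\ell/\gamma$ equals $K_0L/(|M|-\frac23m)$. The size of the control is multiplied by at most a constant times a power of $\ell$, so it is less than $e^{-\ell}=e^{-L\sqrt{|M|/\nu}}$ for small $\nu$.\qed

\end{document}
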